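\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cF{\mathcal{F}}
\newcommand\cE{\mathcal{E}}
\newcommand\ve{\varepsilon}
\newcommand\vt{\vartheta}
\newcommand{\vv}[1]{{\mathbf{#1}}}

\begin{document}

\title[Exponential mixing of analytic extensions]{Almost every analytic compact group extension of a hyperbolic set is exponentially mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Generic compact group extensions of hyperbolic sets are known to mix faster than any power of time. We prove that the typical rate is exponential. The result covers every mixing basic set of a $C^1$ diffeomorphism, including horseshoes and solenoids, and every compact connected Lie group. It holds for all H\"older equilibrium states at once. Exponential mixing is produced by an arbitrarily small real analytic perturbation of the cocycle, and is therefore prevalent and dense in every class from H\"older to analytic. The proof rests on an estimate for the measure that an equilibrium state gives to sublevel sets of polynomials of large degree.
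\end{abstract}

\maketitle

\noindent{\small 2020 {\it Mathematics Subject Classification}\/: Primary 37A25; Secondary 37C20, 37C30, 37D20}

\smallskip

\noindent{\small{\it Keywords and phrases}\/: Compact group extensions, decay of correlations, prevalence, sublevel sets.}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Compact group extensions of hyperbolic maps are among the simplest dynamical systems with a neutral direction. The fibres are moved isometrically, so any mixing along them has to come from cancellation between different orbits of the base. The qualitative theory is well developed. This paper concerns the rate of mixing over a general hyperbolic set, which may be totally disconnected and whose invariant laminations need not be smooth.

We first fix the setting. Let $M$ be a compact smooth manifold, embedded in the unit ball of $\R^m$, and let $f$ be a $C^1$ diffeomorphism of $M$. Let $\Lambda$ be a \emph{mixing basic set} of $f$, that is, a locally maximal hyperbolic set with more than one point on which $f$ is topologically mixing. An \emph{equilibrium state} will always mean the equilibrium state of a H\"older potential on $\Lambda$. Let $G$ be a compact connected Lie group of dimension $d\ge1$, with Haar probability measure $m_G$. A H\"older map $\tau:\Lambda\to G$ is called a \emph{cocycle}, and it defines the extension
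\[
F_\tau:\Lambda\times G\to\Lambda\times G,\qquad F_\tau(z,g):=(f(z),\tau(z)g).
\]
Thus $F_\tau^n(z,g)=(f^nz,\tau_n(z)g)$, where $\tau_n(z):=\tau(f^{n-1}z)\cdots\tau(z)$. For an equilibrium state $\mu$, the \emph{correlations} of two functions on $\Lambda\times G$ are
\[
\operatorname{Cor}_t(\Phi_1,\Phi_2):=\int\Phi_1\cdot\overline{\Phi_2\circ F_\tau^t}-\int\Phi_1\int\overline{\Phi_2}\,,
\]
the integrals being taken against $\mu\times m_G$. We say that $F_\tau$ is \emph{exponentially mixing for $\mu$} if for every $a\in(0,1)$ there are $C,\gamma>0$ such that
\[
|\operatorname{Cor}_t(\Phi_1,\Phi_2)|\le Ce^{-\gamma t}\|\Phi_1\|_{C^a}\|\Phi_2\|_{C^a}
\]
for all $t\ge0$ and all $a$--H\"older functions $\Phi_1,\Phi_2$.

Two results describe the typical behaviour over a general basic set. The first is due to Field, Melbourne and T\"or\"ok \cite{FMT} and the second to Dolgopyat \cite{Do2}. Neither is used in our proofs.

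\begin{theoremA}
Let $f$ be $C^2$ and let $s\ge2$. Then $F_\tau$ is ergodic for all $\tau$ in a $C^2$--open and $C^s$--dense subset of $C^s(M,G)$.
\end{theoremA}

\begin{theoremB}
Let $f$ be smooth. For a generic smooth cocycle, the correlations of smooth functions decay faster than every power of $t$. If $G$ is semisimple, this holds whenever $F_\tau$ is ergodic.
\end{theoremB}

Theorem B leaves the following question.

\medskip

\noindent\textbf{Problem.} \textit{Is a typical compact group extension of a mixing basic set exponentially mixing?}

\medskip

Naud \cite{Na} records a positive answer as a conjecture already for circle extensions of Anosov maps of the two--torus. Exponential rates are known when the base has additional structure. Dolgopyat \cite{Do2} obtained them over expanding maps under a non--integrability condition, and Siddiqi \cite{Si} for locally accessible extensions of Anosov flows with $C^1$ strong distributions. Frame flows in negative curvature are the subject of the recent preprint \cite{Fr}. For the parallel question about flows, exponential mixing is generic for H\"older suspensions of subshifts \cite{Do1}, and three--dimensional Anosov flows are treated by Tsujii \cite{Ts} and by Tsujii and Zhang \cite{TZ}. For extensions of general hyperbolic flows, Pollicott and Zhang \cite{PZ} give criteria for superpolynomial decay.

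We solve the Problem with `typical' understood in the sense of measure. To describe the measure, fix an invariant inner product on the Lie algebra of $G$ and an orthonormal basis $\vv e_1,\dots,\vv e_d$. Let $r>0$ be so small that $X\mapsto\exp(\sum X_k\vv e_k)$ is a diffeomorphism from a neighbourhood of $[-2r,2r]^d$ onto its image, and put
\[
\Psi(X):=\exp\Big(r\sum_{k=1}^d\arctan(X_k)\,\vv e_k\Big)\qquad(X\in\R^d).
\]
Let $\omega_\beta$, indexed by the multi--indices $\beta\in\Z_{\ge0}^m$, be independent standard Gaussian vectors in $\R^d$. The series
\[
\xi(z):=\sum_\beta\omega_\beta\,\frac{z^\beta}{\sqrt{\beta!}}
\]
almost surely defines an entire function, the Bargmann--Fock field. So $\Psi\circ\xi$ is a random real analytic map from $\R^m$ to $G$.

\begin{theorem}\label{main}
Let $\tau',\tau'':\Lambda\to G$ be any H\"older maps and let
\begin{equation}\label{tau}
\tau(z):=\tau'(z)\,\Psi(\xi(z))\,\tau''(z).
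\end{equation}
Then, almost surely, $F_\tau$ is exponentially mixing for every equilibrium state.
\end{theorem}

The exceptional null set does not depend on the equilibrium state. Following Christensen \cite{Ch} and Hunt, Sauer and Yorke \cite{HSY}, call a subset of the group $C^s(M,G)$ \emph{prevalent} if a single probability measure gives full mass to all of its two--sided translates.

\begin{corollary}\label{cor}
Let $0<s\le\infty$, or let $s=\omega$ and let $M$ be an analytic submanifold. The cocycles whose extension is exponentially mixing for every equilibrium state form a prevalent and dense subset of $C^s(M,G)$.
\end{corollary}

\begin{proof}
For prevalence use the law of $\Psi\circ\xi$. For density apply Theorem~\ref{main} along a sequence $r\to0$, with $\tau'$ the identity and $\tau''$ the cocycle to be approximated. For fixed $\xi$, the map $\Psi\circ\xi$ tends to the identity uniformly on a complex neighbourhood of $M$.
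\end{proof}

\begin{remark}
We do not prove that this subset is open, nor that it contains every ergodic semisimple extension. The latter statement would include a well--known open problem. Take a horseshoe with its measure of maximal entropy, and a cocycle that is constant on each strip, with values forming a symmetric set that generates a dense subgroup of $\mathrm{SU}(2)$. Exponential mixing then implies that this set has a spectral gap, which is not known even for almost every such set \cite{GJS,PS}.
\end{remark}

The proof is a Borel--Cantelli argument over the irreducible representations of $G$. A second moment calculation reduces it to the task of changing $\xi$ at one point of an orbit of length $n$ while leaving the other points essentially undisturbed. In the analytic class there are no bump functions, and Lagrange interpolation, which needs degree about $n$, is too costly. We show that a degree well below $n$ suffices for all but exponentially few orbits. The reason is that the stable and unstable directions are transverse, which prevents an equilibrium state from concentrating near an algebraic curve (Proposition~\ref{good}).

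Several of the ingredients have antecedents. Twisted transfer operators, and the study of a frequency $N$ at times of order $\log N$, are as in \cite{Do2}. Averages over Gaussian cocycles were used for abelian extensions by Naud \cite{Na} and Gossart \cite{Go}. Interpolating polynomials along orbits were used to prove prevalence by Kaloshin and Hunt \cite{KH}. Proposition~\ref{good} is a relative of the $(C,\alpha)$--good property from metric Diophantine approximation \cite{KM,KLW}, and we combine it with the dimension count familiar from the polynomial method \cite{Dv}.

\section{Preliminaries for Theorem~\ref{main}}

Throughout, $C$ and $c$ denote positive constants that may change from line to line, unless they have been explicitly fixed. Distances in $\Lambda$ are Euclidean, and $\lambda>1$ is a Lipschitz constant for $f$ and $f^{-1}$.

\subsection{Coding}

Choose a Markov partition of $\Lambda$ into $q$ rectangles of small diameter. It gives a mixing subshift of finite type $(\Sigma,\sigma)$ and a surjection $\Pi:\Sigma\to\Lambda$ with $\Pi\circ\sigma=f\circ\Pi$. Each equilibrium state is the image of a Gibbs measure on $\Sigma$. We use the same letter for both measures, and we regard functions on $\Lambda$ as functions on $\Sigma$. A \emph{central cylinder of radius $t$} is obtained by prescribing $x_{-t},\dots,x_t$. We use the following standard facts; see \cite{Bo1}, \cite[Chapters 1, 3 and 4]{Bo2} and \cite[Chapters 2 and 3]{PP}.

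\begin{itemize}
\item[(i)] The map $\Pi$ is finite--to--one. For some $\theta<1$, the image of a central cylinder of radius $t$ has diameter at most $C\theta^t$.
\item[(ii)] If $x'_i=x_i$ for $i\le0$ and $x''_i=x_i$ for $i\ge0$, then $\Pi x'$ and $\Pi x''$ lie on the local unstable and stable manifolds of $\Pi x$ respectively. These manifolds form continuous families of transverse $C^1$ discs. Hence, if the rectangles are small enough, there is $c_0>0$ such that $v=\Pi x'-\Pi x$ and $v'=\Pi x''-\Pi x$ always satisfy
\begin{equation}\label{angle}
|v\wedge v'|\ge c_0|v|\,|v'|.
\end{equation}
\item[(iii)] The cylinder of an admissible word of length $t\ge1$ has $\mu$--measure between $e^{-Ct}$ and $Ce^{-ct}$.
\item[(iv)] For every $j$, the measure $\mu$ is at most $C$ times the product of its marginals on $(x_i)_{i\le j}$ and $(x_i)_{i>j}$.
\item[(v)] On the one--sided shift $\Sigma^+$ there is a positive H\"older function $p$, the \emph{weight} of $\mu$, such that $\cL u(x):=\sum_{\sigma y=x}p(y)u(y)$ satisfies $\cL1=1$ and $\int v\,\cL u\,d\mu=\int(v\circ\sigma)\,u\,d\mu$. For H\"older $u$, the functions $\cL^tu$ converge to $\int u\,d\mu$ exponentially fast, uniformly on H\"older balls.
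\end{itemize}

The next lemma takes care of the boundaries of the rectangles. Its proof is Bowen's argument for excluding `diamonds'.

\begin{lemma}\label{ball}
For each equilibrium state $\mu$ there are $C,\alpha>0$ with the following property. If $B\subset\R^m$ is a ball of radius $\rho$, then $\Pi^{-1}B$ lies in a set of measure at most $C\rho^\alpha$ that depends only on the coordinates $x_i$ with $i\ge1$. The same holds with $i\le-1$.
\end{lemma}

\begin{proof}
Let $\ve_0$ be an expansivity constant for $f|_\Lambda$. We may assume that the rectangles have diameter less than $\ve_0/3$ and that $\rho$ is small. Let $t$ be the largest integer with $2\rho\lambda^t\le\ve_0/3$. Suppose that $x,x'\in\Pi^{-1}B$ satisfy $x_1=x_1'$ and $x_t=x_t'$, and put $w=x_1\cdots x_t$ and $w'=x'_1\cdots x'_t$. For $1\le i\le t$, the rectangles labelled $x_i$ and $x_i'$ are within $\ve_0/3$ of each other.

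Take a sequence in $\Sigma$ with infinitely many disjoint occurrences of $w$. Replacing any one of them by $w'$ gives an admissible sequence, which has the same image under $\Pi$ by expansivity. Since $\Pi$ is finite--to--one, $w=w'$. Thus $\Pi^{-1}B$ is covered by $q^2$ cylinders on the coordinates $1,\dots,t$, and (iii) applies. The second statement is symmetric.
\end{proof}

\subsection{Twisted transfer operators}

For $0<\vt<1$ let $d_\vt(x,x'):=\vt^t$, where $t$ is the least $|i|$ with $x_i\ne x_i'$. Write $|u|_\vt$ for the Lipschitz constant of $u$ in this metric, and $\|u\|_\vt:=\|u\|_\infty+|u|_\vt$.

We recall the reduction to a one--sided cocycle. For $x\in\Sigma$, form $\bar x$ by replacing $(x_i)_{i<0}$ with a fixed admissible past depending only on $x_0$. Put
\[
h(x):=\lim_{n\to\infty}\tau_n(\bar x)^{-1}\tau_n(x),\qquad \tau^+(x):=h(\sigma x)\,\tau(x)\,h(x)^{-1}.
\]
The metric on $G$ is bi--invariant, so the convergence is exponentially fast and $h$ is H\"older. Moreover $\tau^+(x)=\lim\tau_{n-1}(\overline{\sigma x})^{-1}\tau_n(\bar x)$ depends only on $(x_i)_{i\ge0}$. The map $(x,g)\mapsto(x,h(x)g)$ preserves $\mu\times m_G$ and conjugates the extension of $\sigma$ by $\tau$ to the extension $F^+$ by $\tau^+$. For the cocycle \eqref{tau} the H\"older exponent is not random. So there is a non--random $\vt_0<1$ such that $h$ and $\tau^+$ are $d_\vt$--Lipschitz for all $\vt\ge\vt_0$.

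Let $(\pi,V_\pi)$ be an irreducible unitary representation of $G$. Its \emph{frequency} $N=N_\pi\ge0$ is defined by $\sum_kd\pi(\vv e_k)^2=-N^2$. The map $\pi$ is $N$--Lipschitz in the operator norm, and Weyl's law gives
\begin{equation}\label{weyl}
\sum_{N_\pi\le T}(\dim\pi)^2\le CT^d\qquad(T\ge1).
\end{equation}
For an equilibrium state $\mu$ with weight $p$, and for $u:\Sigma^+\to V_\pi$, define
\[
\cL_{\mu,\pi}u(x):=\sum_{\sigma y=x}p(y)\,\pi(\tau^+(y))\,u(y).
\]
Suppose that $\vt\ge\vt_0$ and that $p$ is $d_\vt$--Lipschitz. Comparing corresponding preimages of two points gives the usual inequalities
\begin{equation}\label{LY}
\|\cL_{\mu,\pi}^tu\|_\infty\le\|u\|_\infty,\qquad|\cL_{\mu,\pi}^tu|_\vt\le C(1+N)\|u\|_\infty+\vt^t|u|_\vt\,,
\end{equation}
with $C$ independent of $t$ and $\pi$. By Hennion's theorem \cite{He}, it follows that $\cL_{\mu,\pi}$ has essential spectral radius at most $\vt$ on the $d_\vt$--Lipschitz functions.

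\section{A spectral estimate and the proof of Theorem~\ref{main}}

From now on $\tau$ is the random cocycle \eqref{tau}, and $\E$ denotes expectation over the Gaussian variables. Theorem~\ref{main} is a consequence of the following uniform spectral gap.

\begin{theorem}\label{spectral}
Almost surely, for every equilibrium state $\mu$ there are $\vt\in[\vt_0,1)$ and $C,\gamma>0$ such that
\begin{equation}\label{gap}
\|\cL_{\mu,\pi}^t\|_\vt\le C(1+N_\pi)^{d+4}e^{-\gamma t}
\end{equation}
for all $t\ge0$ and all non--trivial irreducible representations $\pi$.
\end{theorem}

\begin{proof}[Deduction of Theorem~\ref{main}]
Let $\Phi_1,\Phi_2$ have $C^a$ norm at most one. Lift them to $\Sigma\times G$ and apply the conjugacy, so that they are H\"older observables for $F^+$. Let $s\ge1$ be an integer. Form $\Phi_i'$ by taking the conditional expectation of $\Phi_i$ given $x_{-s},\dots,x_s$ and $g$, and then discarding the Peter--Weyl components with $N_\pi>e^s$. This preserves the mean, and H\"older continuity gives $\|\Phi_i-\Phi_i'\|_{L^2}\le Ce^{-cs}$. (For the second operation, compare with the heat semigroup of $G$ at time $e^{-2s}$.)

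Composing both functions with $(F^+)^s$ does not change their correlations, and it makes them independent of the negative coordinates. We can then write
\[
\Phi_i'\circ(F^+)^s(x,g)=\sum_{N_\pi\le e^s}\ \sum_{k=1}^{\dim\pi}\big\langle u^{(i)}_{\pi,k}(x),\pi(g)v_k\big\rangle,\qquad\|u^{(i)}_{\pi,k}\|_\vt\le Ce^{Cs},
\]
where $(v_k)$ is an orthonormal basis of $V_\pi$. By Schur orthogonality and (v),
\[
\int\Phi_1'\cdot\overline{\Phi_2'\circ(F^+)^t}=\sum_{\pi,k}\frac1{\dim\pi}\int\big\langle\cL_{\mu,\pi}^tu^{(1)}_{\pi,k},u^{(2)}_{\pi,k}\big\rangle\,d\mu .
\]
Apply (v) to the trivial representation and \eqref{gap} to the others. In view of \eqref{weyl}, we obtain $|\operatorname{Cor}_t(\Phi_1,\Phi_2)|\le Ce^{-cs}+Ce^{Cs-ct}$. It remains to take $s=\lceil\ve t\rceil$ with $\ve>0$ small.
\end{proof}

Randomness enters the proof of Theorem~\ref{spectral} only through the next statement, which is proved in \S\ref{secmoment}.

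\begin{theorem}\label{moment}
For each equilibrium state $\mu$ there is $c_1>0$ with the following property. For every integer $K\ge1$ there is $C_K$ such that
\[
\E\,\Big\|\int_E\pi(\tau_n)\,d\mu\Big\|^2\le C_K\dim\pi\,\Big(Ne^{-c_1n}+\big(e^{n^{9/10}}/N\big)^K\Big)
\]
for all $n\ge1$, all Borel sets $E\subset\Sigma$ and all irreducible $\pi$ of frequency $N\ge1$.
\end{theorem}

\subsection{Proof of Theorem~\ref{spectral} modulo Theorem~\ref{moment}}

Fix $\vt\ge\vt_0$ and an equilibrium state $\mu$ whose weight $p$ is $d_\vt$--Lipschitz. We first treat large frequencies for all equilibrium states close to $\mu$.

\medskip
\noindent\emph{Choice of constants.} Let $0<\delta<1$ and put $\ell:=\lfloor\delta n\rfloor$. Let $\cE_n$ be the family of subsets of $\Sigma$ obtained by prescribing at most $5\ell+2$ of the coordinates $x_{-n},\dots,x_{2n}$. By the entropy bound for binomial coefficients and by (iii), we can fix $\delta$ so small that, for large $n$,
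\begin{equation}\label{delta}
\#\cE_n\le e^{c_1n/20}\qquad\text{and}\qquad\mu(B)\ge e^{-c_1n/20}
\end{equation}
for every non--empty cylinder $B$ of length $\ell+1$. Next fix $\gamma>0$ and then $\ve>0$ such that
\begin{equation}\label{constants}
2\gamma=\min\Big\{\frac{c_1}{10},\ \frac\delta2\log\frac1\vt\Big\},\qquad 1+\ve\sum_{j\ge1}\vt^{j/2-1}\le e^\gamma .
\end{equation}
To a representation of large frequency $N$ we attach the time
\[
n=n(\pi):=\lceil A\log N\rceil,\qquad A:=(2d+5)/\gamma .
\]

\medskip
\noindent\emph{The Borel--Cantelli step.} Apply Theorem~\ref{moment} with $K\ge2Ac_1$. For large $N$ we have $e^{n^{9/10}}\le N^{1/2}$, so the second moment is at most $CN^{d+1}e^{-c_1n}$. By Chebyshev's inequality and \eqref{delta}, the statement
\begin{equation}\label{BC}
\Big\|\int_E\pi(\tau_n)\,d\mu\Big\|\le e^{-c_1n/5}\qquad\text{for all }E\in\cE_n
\end{equation}
fails with probability at most $CN^{d+1}e^{-c_1n/2}\le CN^{-d-4}$. By \eqref{weyl} these probabilities have a finite sum over $\pi$. Hence, almost surely, \eqref{BC} holds for all but finitely many $\pi$. Fix such a sample.

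\medskip
\noindent\emph{Nearby equilibrium states.} Let $\nu$ be any equilibrium state whose weight has the form $p\,(1+\psi)$ with $\|\psi\|_\vt<\ve$. Constants may now depend on $\nu$ and on the sample, but not on $\pi$. We have
\[
\cL_{\nu,\pi}^nu=\cL_{\mu,\pi}^n(Wu),\qquad W:=\prod_{i=0}^{n-1}(1+\psi\circ\sigma^i).
\]
Taking differences of successive conditional expectations, write $\psi=\sum_{j\ge1}\psi_j$, where $\psi_j$ depends on $x_0,\dots,x_{j-1}$ and $\|\psi_j\|_\infty\le\ve\vt^{j-1}$. Put $\psi_0:=1$. For $\vv j=(j_0,\dots,j_{n-1})\in\Z_{\ge0}^n$ let $W_{\vv j}:=\prod_i\psi_{j_i}\circ\sigma^i$. This function depends on at most $|\vv j|:=\sum_ij_i$ coordinates. Then $W=\sum_{\vv j}W_{\vv j}$, and \eqref{constants} gives
\begin{equation}\label{expand}
\sum_{\vv j}\vt^{-|\vv j|/2}\|W_{\vv j}\|_\infty\le e^{\gamma n}.
\end{equation}

Let $\|u\|_\vt\le1$ and let $B$ be a cylinder on the coordinates $0,\dots,\ell$. By (v) and the definition of $\tau^+$,
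\begin{equation}\label{average}
\int_B\cL_{\nu,\pi}^nu\,d\mu=\int_{\sigma^{-n}B}W\,\pi(h\circ\sigma^n)\,\pi(\tau_n)\,\pi(h)^{-1}u\,d\mu .
\end{equation}
On each central cylinder of radius $\ell$, replace $h$ and $u$ by their values at one point of that cylinder. Then discard the terms of $W$ with $|\vv j|>\ell$. By \eqref{expand} and \eqref{constants}, the total error is at most
\[
CN\vt^{\ell/2}e^{\gamma n}\mu(B)\le CNe^{-\gamma n}\mu(B).
\]
In each remaining term, the domain of integration and the factors other than $\pi(\tau_n)$ together involve at most $5\ell+2$ coordinates, all with indices in $[-n,2n]$. So the domain splits into sets of $\cE_n$ on which those factors are constant. By \eqref{delta}, \eqref{BC} and \eqref{expand}, the remaining terms contribute at most
\[
e^{\gamma n}\,e^{c_1n/20}\,e^{-c_1n/5}\le e^{\gamma n-c_1n/10}\mu(B)\le e^{-\gamma n}\mu(B).
\]
Thus the average of $\cL_{\nu,\pi}^nu$ over $B$ has norm at most $CNe^{-\gamma n}$. By \eqref{LY}, its oscillation on $B$ is at most $CN\vt^\ell$. Therefore $\|\cL_{\nu,\pi}^nu\|_\infty\le CNe^{-\gamma n}$.

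A second application of \eqref{LY} gives
\[
\|\cL_{\nu,\pi}^{2n}\|_\vt\le CN^2e^{-\gamma n}\le e^{-\gamma n/2}
\]
for large $N$, since $e^{\gamma n/2}\ge N^{d+5/2}$. Now divide $t$ by $2n$ and use \eqref{LY} for the remainder. We find that, for all but finitely many $\pi$,
\begin{equation}\label{high}
\|\cL_{\nu,\pi}^t\|_\vt\le CNe^{\gamma n/2}e^{-\gamma t/4}\le CN^{d+4}e^{-\gamma t/4}\qquad(t\ge0).
\end{equation}

\medskip
\noindent\emph{All equilibrium states.} Every weight is $d_{\vt^2}$--Lipschitz for some rational $\vt\in[\vt_0,1)$. For fixed $\vt$, such weights are $\|\cdot\|_\vt$--limits of locally constant functions, so they form a separable set in this norm. Countably many of the neighbourhoods considered above therefore cover them. These neighbourhoods are not random. Hence, almost surely, every equilibrium state $\nu$ satisfies \eqref{high} for some $\vt$ and $\gamma$ and for all but finitely many $\pi$.

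\medskip
\noindent\emph{The remaining representations.} It now suffices to show that $\cL_{\nu,\pi}$ has spectral radius less than one for each non--trivial $\pi$. Suppose not. By \eqref{LY} and the bound on the essential spectral radius, there is a Lipschitz $u\ne0$ with $\cL_{\nu,\pi}u=\zeta u$ and $|\zeta|=1$. Let $\cL$ be the untwisted operator of $\nu$. Then $|u|\le\cL|u|$, and both sides have the same integral. So $\cL|u|=|u|$, and by (v) we may assume that $|u|\equiv1$. Strict convexity of the norm now gives
\[
\pi(\tau^+(y))\,u(y)=\zeta\,u(\sigma y)\qquad(y\in\Sigma^+).
\]
Consequently, any non--zero component of $u^{\otimes k}$ in an irreducible summand $\pi'$ of $\pi^{\otimes k}$ is an eigenfunction of $\cL_{\nu,\pi'}$ with eigenvalue $\zeta^k$. By \eqref{high}, only finitely many $\pi'$ can arise in this way as $k$ varies.

Fix $x$. It follows that the powers of the function $g\mapsto\langle\pi(g)u(x),u(x)\rangle$ span a finite--dimensional space, so this function takes finitely many values. As $G$ is connected, it is identically one. Then $u(x)$ is an invariant vector and $\pi$ is trivial. This contradiction completes the proof of Theorem~\ref{spectral} modulo Theorem~\ref{moment}.\hfill$\square$

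\section{Proof of Theorem~\ref{moment}}\label{secmoment}

For a real polynomial $\phi=\sum c_\beta z^\beta$ on $\R^m$, put
\[
|\phi|_1:=\sum_\beta|c_\beta|,\qquad\|\phi\|_*:=\Big(\sum_\beta\beta!\,c_\beta^2\Big)^{1/2}.
\]
The second norm measures the cost of moving the field $\xi$ in the direction $\phi$. For $x\in\Sigma$ we write $z_i=z_i(x):=f^i(\Pi x)$. The main ingredient is the following interpolation statement, whose proof is postponed to \S\ref{secinterp}.

\begin{proposition}\label{interp}
For each equilibrium state $\mu$ there is $c_2>0$ such that the following holds for all large $n$ and every set $Y\subset\Lambda$ of at most $n$ points. For all $x$ outside a set of measure at most $e^{-c_2n}$, there are at least $\sqrt n$ indices $j\in[0,n)$ for which some real polynomial $\phi$ satisfies
\begin{itemize}
\item[(a)] $\phi(z_j)=1$, and $\phi$ vanishes on $Y$;
\item[(b)] $|\phi(z_i)|\le e^{-n}$ for all $i\in[0,n)$ with $i\ne j$;
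\item[(c)] $\|\phi\|_*\le\exp(n^{9/10})$.
\end{itemize}
\end{proposition}

We also need the fact that a little Gaussian noise damps a large frequency.

\begin{lemma}\label{noise}
Let $Z$ be a standard Gaussian vector in $\R^d$. For $X\in\R^d$, $0<\kappa\le1$ and $\pi$ irreducible of frequency $N\ge1$,
\[
\big\|\E\,\pi(\Psi(X+\kappa Z))\big\|\le\frac{C(1+|X|^2)}{\kappa N}\,.
\]
\end{lemma}

\begin{proof}
Put $\Theta:=\pi\circ\Psi$ and $T:=\E\,\Theta(X+\kappa Z)$. Let $U_k$ be the pull--back under $\Psi$ of the right--invariant vector field defined by $\vv e_k$, so that $U_k\Theta=d\pi(\vv e_k)\Theta$. By the choice of $r$,
\[
U_k(X)=\sum_l(1+X_l^2)\,b_{kl}(\arctan X_1,\dots,\arctan X_d)\,\partial_l\,,
\]
where the functions $b_{kl}$ and their first derivatives are bounded. Hence $|U_k|+|\operatorname{div}U_k|\le C(1+|X|^2)$. Integration by parts gives
\[
d\pi(\vv e_k)\,T=\E\Big[\big(\kappa^{-1}Z\cdot U_k-\operatorname{div}U_k\big)\,\Theta\Big],
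\]
where the functions on the right are evaluated at $X+\kappa Z$. This has norm at most $C(1+|X|^2)/\kappa$. The lemma follows, because $N^2|Tv|^2=\sum_k|d\pi(\vv e_k)Tv|^2$ for all $v\in V_\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{moment} modulo Proposition~\ref{interp}]
By adjusting $C_K$ we may assume that $n$ is large, and in particular that $\sqrt n\ge K$. Bounding the operator norm by the Hilbert--Schmidt norm, we have
\begin{equation}\label{HS}
\E\,\Big\|\int_E\pi(\tau_n)\,d\mu\Big\|^2\le\dim\pi\iint\big\|\E\,\pi\big(\tau_n(x)\tau_n(y)^{-1}\big)\big\|\,d\mu(x)\,d\mu(y).
\end{equation}
Fix $y$ and apply Proposition~\ref{interp} with $Y=\{z_i(y):0\le i<n\}$. The exceptional $x$ contribute at most $e^{-c_2n}$ to the inner integral. Fix any other $x$, and choose $K$ of the indices provided, say $j_1,\dots,j_K$, with polynomials $\phi_1,\dots,\phi_K$. Put $w_i:=z_i(x)$ and $w_{n+i}:=z_i(y)$ for $0\le i<n$.

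The $d$ components of $\xi$ are independent and identically distributed. Let $\xi^1$ be one of them. For real numbers $t_i$, the Cauchy--Schwarz inequality gives
\[
\Big(\sum_it_i\phi_a(w_i)\Big)^2\le\|\phi_a\|_*^2\sum_\beta\frac1{\beta!}\Big(\sum_it_iw_i^\beta\Big)^2=\|\phi_a\|_*^2\ \E\Big(\sum_it_i\xi^1(w_i)\Big)^2 .
\]
Put $\kappa:=K^{-1/2}\exp(-n^{9/10})$. By (c), the matrix with entries
\[
\E\big[\xi^1(w_i)\xi^1(w_{i'})\big]-\kappa^2\sum_{a=1}^K\phi_a(w_i)\phi_a(w_{i'})
\]
is positive semidefinite. The vectors $\xi(w_i)$ therefore have the same joint law as
\begin{equation}\label{split}
X^{(i)}+\kappa\sum_{a=1}^K\phi_a(w_i)Z_a\qquad(0\le i<2n).
\end{equation}
Here $Z_1,\dots,Z_K$ are independent standard Gaussian vectors in $\R^d$. The family $(X^{(i)})$ is centred Gaussian and independent of them, and its coordinates have variance at most $e^{|w_i|^2}\le e$.

In \eqref{split}, replace $\phi_a(w_i)$ by zero whenever $i\ne j_a$. The map $\pi\circ\Psi$ is unitary--valued and $CN$--Lipschitz. So, by (a) and (b), this changes the expectation of $\pi(\tau_n(x)\tau_n(y)^{-1})$ by at most $C_KnNe^{-n}$.

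Now condition on $(X^{(i)})$. The modified product consists of fixed unitary matrices and of the $K$ independent matrices $\pi(\Psi(X^{(j_a)}+\kappa Z_a))$, each occurring once. By Lemma~\ref{noise}, its expectation has norm at most
\[
\E\prod_{a=1}^K\frac{C(1+|X^{(j_a)}|^2)}{\kappa N}\le C_K\big(e^{n^{9/10}}/N\big)^K .
\]
Substituting these bounds into \eqref{HS} proves the theorem with $c_1=\min\{c_2,1/2\}$.
\end{proof}

\section{Proof of Proposition~\ref{interp}}\label{secinterp}

The norm $|\cdot|_1$ is submultiplicative. A polynomial $P$ of degree at most $D$ is bounded by $|P|_1$ on the unit ball, is $D|P|_1$--Lipschitz there, and satisfies $\|P\|_*\le\sqrt{D!}\,|P|_1$.

Since $\Lambda$ is infinite, it has both stable and unstable directions, and so $m\ge2$. A \emph{$D$--system} is a family $\vv P=(P_{kl})_{1\le k<l\le m}$, where $P_{kl}$ is a real polynomial of degree at most $D$ in the $k$th and $l$th coordinates with $|P_{kl}|_1=1$. For $0<\rho<1$ define
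\[
\eta:=\frac12\Big(\frac{\rho}{6D}\Big)^{2D},\qquad S(\vv P,\rho):=\Big\{z\in\Lambda:\ \max_{k<l}|P_{kl}(z)|\le\eta\Big\}.
\]
We shall use the following sublevel set estimate, which is proved in \S\ref{secgood}.

\begin{proposition}\label{good}
Let $\mu$ be an equilibrium state and let $\alpha$ be as in Lemma~\ref{ball}. There is $C>0$ such that, for all $D\ge1$, all $D$--systems $\vv P$ and all $0<\rho<1$,
\[
\mu\big\{z\in\Lambda:\ \operatorname{dist}(z,S(\vv P,\rho))\le\rho\big\}\le CD^{m^2}\rho^\alpha .
\]
\end{proposition}

For the rest of this section $n$ is large and
\[
D:=\lceil2\sqrt n\,\rceil,\qquad b:=\lceil n^{4/5}\rceil,\qquad H:=\lceil n^{3/10}\rceil,\qquad\rho:=n^{-(m^2+3)/\alpha}.
\]
By (i), we can choose an integer $L$ of order $\log n$ such that the image of every central cylinder of radius $L$ has diameter at most $\rho$. Choose a point in the image of each central cylinder, and let $z_i^{(t)}$ be the point chosen for the cylinder of radius $t$ that contains $\sigma^ix$. It depends only on $x_{i-t},\dots,x_{i+t}$. Let $\cF_j$ be the $\sigma$--algebra generated by $(x_i)_{i\le j}$.

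\subsection{Most times are regular}

Let $J$ be the set of multiples of $2L+1$ in $[0,n)$, and let $j\in J$. The polynomials of degree at most $D$ in two variables form a space of dimension greater than $2n$. So there is a $D$--system $\vv P_j^-$ all of whose members vanish on
\[
Y\cup\{z_i^{(b)}:\ 0\le i<j-2b\}.
\]
We choose it as a function of the finitely many coordinates of $x$ that determine this set. These coordinates have indices less than $j-b$. Consider the following two events.
\begin{itemize}
\item[$\mathsf A_j$:] The image of the central cylinder of radius $L$ containing $\sigma^jx$ meets $S(\vv P_j^-,\rho)$.
\item[$\mathsf B_j$:] We have $|z_j^{(L)}-z_i^{(L)}|\le3\rho$ for some $i$ with $L\le j-i\le n$.
\end{itemize}
Both belong to $\cF_{j+L}$.

The system $\vv P_j^-$ is $\cF_{j-L-1}$--measurable. Once it is fixed, $\mathsf A_j$ is a condition on $x_{j-L},\dots,x_{j+L}$ that forces $z_j$ to lie within $\rho$ of $S(\vv P_j^-,\rho)$. By (iv) and Proposition~\ref{good},
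\[
\mu(\mathsf A_j\mid\cF_{j-L-1})\le CD^{m^2}\rho^\alpha .
\]
The points $z_i^{(L)}$ with $i\le j-L$ are $\cF_j$--measurable, and $\mathsf B_j$ forces $z_j$ into one of at most $n$ balls of radius $4\rho$ centred at them. By (iv) and Lemma~\ref{ball}, $\mu(\mathsf B_j\mid\cF_j)\le Cn\rho^\alpha$. The choice of $\rho$ now gives
\begin{equation}\label{conditional}
\mu(\mathsf A_j\cup\mathsf B_j\mid\cF_{j-L-1})\le1/n .
\end{equation}

The elements of $J$ are $2L+1$ apart. Conditioning successively in \eqref{conditional}, we see that any $k$ specified events $\mathsf A_j\cup\mathsf B_j$ occur together with probability at most $n^{-k}$. The probability that at least a third of them occur is thus at most
\[
2^{\#J}\,n^{-\#J/3}\le e^{-cn},
\]
because $\#J\ge cn/\log n$.

Now reverse the direction of time. We use systems $\vv P_j^+$ vanishing on $Y$ and on the points $z_i^{(b)}$ with $j+2b<i<n$, and we consider the indices with $L\le i-j\le n$. The same bound holds. Call $j\in J$ \emph{regular} if none of the four events occurs. Then, outside a set of measure $e^{-c_2n}$ with $c_2>0$ independent of $Y$, there are at least $\#J/3\ge\sqrt n$ regular indices.

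\subsection{The polynomial at a regular time}

Let $j$ be regular. We first show that
\begin{equation}\label{apart}
|z_j-z_i|\ge n^{-C}\qquad(0<|i-j|\le n).
\end{equation}
If $|i-j|\ge L$, then regularity gives $|z_j-z_i|>\rho$. Otherwise put $s:=i-j$ and $k:=\lceil L/|s|\rceil$, so that $L\le k|s|<2L$. Then
\[
\rho<|z_j-z_{j+ks}|\le\sum_{l=0}^{k-1}|f^{ls}z_j-f^{ls}z_i|\le L\lambda^{2L}|z_j-z_i| ,
\]
and \eqref{apart} follows because $L=O(\log n)$.

Regularity also shows that $z_j$ lies in neither of the sets $S(\vv P_j^\pm,\rho)$. So there are members $P^\pm$ of the systems $\vv P_j^\pm$ with $|P^\pm(z_j)|>\eta$. Define
\[
\phi(z):=\left(\frac{P^-(z)\,P^+(z)}{P^-(z_j)\,P^+(z_j)}\right)^{H}\prod_{0<|i-j|\le2b}\frac{(z-z_i)\cdot(z_j-z_i)}{|z_j-z_i|^2}\,.
\]
Property (a) is clear. The degree of $\phi$ is at most $2DH+4b=O(n^{4/5})$. Since $\log(1/\eta)=O(\sqrt n\log n)$, inequality \eqref{apart} gives
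\[
|\phi|_1\le\eta^{-2H}n^{Cb}\le\exp(Cn^{4/5}\log n).
\]
Together these two bounds imply (c).

For (b), note that $\phi(z_i)=0$ when $0<|i-j|\le2b$. For every other $i\ne j$ in $[0,n)$, one of the polynomials $P^\pm$ vanishes at $z_i^{(b)}$. By (i), its absolute value at $z_i$ is at most $CD\theta^b$. Hence
\[
|\phi(z_i)|\le(CD\theta^b)^H\exp(Cn^{4/5}\log n)\le e^{-n},
\]
since $bH\ge n^{11/10}$. This proves Proposition~\ref{interp} modulo Proposition~\ref{good}.\hfill$\square$

\section{Proof of Proposition~\ref{good}}\label{secgood}

We begin by showing that a planar sublevel set lies close to a small number of almost straight pieces. Call a set $\Gamma\subset\R^2$ \emph{$\ve$--straight} if there is a unit vector $\vv n$ such that $|\vv n\cdot(y-y')|\le\ve|y-y'|$ for all $y,y'\in\Gamma$.

\begin{lemma}\label{straight}
Let $0<\ve<1$ and let $P$ be a real polynomial in two variables, of degree at most $D$, with $|P|_1=1$. There are at most $C_\ve D^2$ closed $\ve$--straight sets such that every $y\in[-1,1]^2$ with $|P(y)|\le\eta$ is within $2\rho$ of one of them.
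\end{lemma}

\begin{proof}
By Sard's theorem, we can choose $\eta'\in(\eta,2\eta)$ such that $\pm\eta'$ are regular values of $P$. Then $\Gamma:=\{|P|=\eta'\}$ is a smooth curve, possibly empty.

Let $y$ be as in the statement. Interpolate $P$ on the grid $y+(\rho/D)\{0,\dots,D\}^2$. Each Lagrange basis polynomial is a product of $2D$ linear factors of $|\cdot|_1$--norm at most $3D/\rho$. Therefore
\[
1=|P|_1\le(D+1)^2(3D/\rho)^{2D}\max_{\rm grid}|P|\le(6D/\rho)^{2D}\max_{\rm grid}|P| .
\]
So $|P|\ge2\eta$ at some point of the grid. The segment from $y$ to that point has length at most $2\rho$ and meets $\Gamma$.

It remains to cut up $\Gamma$. Cover the plane by $O(1/\ve)$ closed convex sectors of angle $\ve$. For each sign and each sector, consider the set where $P=\pm\eta'$ and $\nabla P$ lies in the sector. It is defined by four non--strict polynomial inequalities of degree at most $D$. By Milnor's bound \cite[Theorem 3]{Mi}, a subset of $\R^2$ defined by non--strict polynomial inequalities whose degrees sum to $D'$ has $O((1+D')^2)$ connected components. So our set has $O(D^2)$ components.

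Two points of one component are joined by an arc of $\Gamma$ inside that component. With a suitable orientation, the tangent to this arc stays in the sector turned through a right angle. By convexity the chord lies there too. Thus each component is $\ve$--straight, with $\vv n$ the axis of the sector.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{good}]
Fix $\ve<\min\{1,c_0/(4m)\}$, where $c_0$ is the constant in \eqref{angle}, and apply Lemma~\ref{straight} to each $P_{kl}$. Choose one of the resulting sets $\Gamma_{kl}$ for every pair $k<l$. Let $T$ be the closed set of $z\in\Lambda$ whose projection to the $(k,l)$--plane is within $3\rho$ of $\Gamma_{kl}$ for all $k<l$. The set in the proposition is covered by at most $CD^{m(m-1)}$ such sets $T$. It is therefore enough to prove that $\mu(T)\le C\rho^\alpha$.

Put $R:=12\rho/\ve$. Let $v$ be the difference of two points of $T$, and suppose that $|v|>R$. If $\vv n_{kl}$ is the unit vector attached to $\Gamma_{kl}$, then
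\[
|\vv n_{kl}\cdot(v_k,v_l)|\le\ve(|v|+6\rho)+6\rho\le2\ve|v| .
\]
Let $v'$ be a second such difference. Computing the determinant in an orthonormal basis containing $\vv n_{kl}$, we get $|v_kv_l'-v_lv_k'|\le4\ve|v|\,|v'|$ for all $k<l$. Consequently
\[
|v\wedge v'|\le4m\ve\,|v|\,|v'|<c_0|v|\,|v'| .
\]
Comparison with \eqref{angle} shows that every $x\in\Pi^{-1}T$ has at least one of the following properties.
\begin{itemize}
\item[(u)] Every $x'\in\Pi^{-1}T$ with $x_i'=x_i$ for all $i\le0$ satisfies $|\Pi x'-\Pi x|\le R$.
\item[(s)] Every $x'\in\Pi^{-1}T$ with $x_i'=x_i$ for all $i\ge0$ satisfies $|\Pi x'-\Pi x|\le R$.
\end{itemize}
Each property defines a Borel set, since its complement in $\Pi^{-1}T$ is $\sigma$--compact.

Fix $(x_i)_{i\le0}$. The sequences with this past that have property (u) are all mapped into a single ball of radius $R$. By Lemma~\ref{ball}, their futures $(x_i)_{i\ge1}$ lie in a set of measure at most $CR^\alpha$. By (iv) and Fubini's theorem, the set of all sequences with property (u) has measure at most $CR^\alpha$. The same argument with time reversed applies to (s). Hence $\mu(T)\le C\rho^\alpha$. This establishes Proposition~\ref{good} and completes the proof of Theorem~\ref{main}.
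\end{proof}

\end{document}
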